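\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathcal{H}\mkern-2mu\mathit{om}}
\newcommand{\PROP}{\textsc{prop}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\eval}{eval}

\begin{document}

\title{Networks in Bounded Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  It is shown that large classes of networks, the graphs that serve as
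  expressions in multilinear algebra, can be told apart by evaluating
  them on a vector space whose dimension does not grow with their size.
  In particular, the free \PROP\ on any countable signature in which
  every operation has an output embeds into the \PROP\ of multilinear
  maps on one space of dimension $128$. For networks with sinks or
  feedbacks the dimension is bounded in terms of the number of these,
  and for free wheeled operads it is again an absolute constant.

  Furthermore, two words have the same trace on all $6\times6$ matrices
  only if they are cyclic shifts of each other, and two elements of a
  free group have the same trace under all representations in
  $\SL_{12}(\C)$ only if they are conjugate. This settles the question
  of whether characters of some fixed degree separate the conjugacy
  classes of a free group. It also implies that these classes are
  separated in finite quotients of polynomial size.

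  Whether one dimension suffices for all networks without restriction
  is left open.
\end{abstract}

\section{Introduction}

A notation for expressions has two duties. It should identify
expressions that are always equal, and it should keep apart those that
are not. For multilinear algebra, Hellstr\"om~\cite{H1} develops a
notation of \emph{networks}: acyclic graphs with operations at the
vertices and ordered inputs and outputs. He proves that two expressions
are equal modulo the \PROP\ axioms exactly when their networks are
isomorphic. Rewriting theories for such graphs~\cite{H1,H2,BGKSZ} rest on
this identification.

The \PROP s one usually has in mind are more concrete than the axioms.
They are the \PROP s $\Hom_V$, whose elements are the linear maps
$V^{\otimes n}\to V^{\otimes m}$ for one vector space $V$. When $V$ is
finite-dimensional one may also feed outputs back into inputs, and so
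take traces. If $V$ may be chosen after the networks have been seen, then
distinct networks can be given distinct values. But in applications it is
$V$ that is fixed, whereas the expressions grow. Does the notation then
still keep apart only things that can be different?

For very small $V$ it does not. All $2\times2$ matrices satisfy
\begin{equation} \label{Eq:Pare}
  \tr(AABBAB) = \tr(AABABB),
\end{equation}
although the two words are not cyclic shifts of each other. One might
expect something similar in every dimension. The value of a network with
$n$ vertices is a polynomial of degree $n$ in a fixed number of
variables. These values therefore span a space whose dimension is
polynomial in $n$, while there are exponentially many networks. Linear
relations between the values are thus abundant, and the issue is whether
any of them has only two terms. In the cases treated here, the answer is
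that from some small dimension on, none has.

\subsection{Structure of this text}

There are two themes. The first is the case where all operations have one
input and one output, so that a network with feedback is made up of
words and cyclic words. This is the subject of
Section~\ref{Sec:Wheels}. The second is general networks, which are
defined in Section~\ref{Sec:Networks} and dealt with in
Sections~\ref{Sec:Tours} and~\ref{Sec:Completeness}. Both themes use a
lemma on abelian groups, found in Section~\ref{Sec:Invariants}. A reader
who only cares about words needs nothing but
Sections~\ref{Sec:Invariants} and~\ref{Sec:Wheels}.

The closest earlier work on networks is that of Hasegawa, Hofmann, and
Plotkin~\cite{HHP}, who proved that finite-dimensional vector spaces are
complete for networks with feedback, and that of Selinger~\cite{Selinger},
who extended this to Hilbert spaces and adjoints. In both, the dimension
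grows with the network. Selinger records \eqref{Eq:Pare}, crediting it to
Par\'e, and leaves open whether a bounded dimension would do.

For free groups the question is older. Horowitz~\cite{Horowitz} found
arbitrarily large sets of non-conjugate elements that have the same trace
under all representations in $\SL_2(\C)$. Whether there are such pairs
for $\SL_n(\C)$ with $n\geq3$ is taken up by Lawton, Louder, and
McReynolds~\cite{LLM}. They show that if one fixed degree separates all
conjugacy classes, then polynomial conjugacy separability follows. I know
of no earlier proof that such a degree exists.

Some of the tools are borrowed. Lemma~\ref{L:Orbit} is in substance due
to Gr\"unbaum and Moore~\cite{GM} for cyclic groups and to
Pebody~\cite{Pebody} for abelian groups. The last step of the proof given
here is the Helly property studied by Domokos~\cite{Domokos}. The tour of
a spanning tree is a standard device in the theory of maps; see for
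example Bernardi~\cite{Bernardi}. What is added here is a way of reading
the required correlations off tensors of bounded size, and a way of
removing inverses at the price of doubling the dimension.

\subsection{Preview of results}

The following table gives, for each class of expressions, a dimension in
which any two of them that differ can be given different values.
\begin{center}
  \begin{tabular}{lll}
    Expressions & Dimension & Theorem \\ \hline
    traces of words & $6$ & \ref{S:Words} \\
    traces of elements of a free group & $12$ & \ref{S:FreeGroup} \\
    acyclic networks without sinks & $128$ & \ref{S:Acyclic} \\
    acyclic networks of depth $z$ & $128(z+1)^2$ & \ref{S:Acyclic} \\
    networks with $s$ sinks and $f$ feedbacks & $\delta(1+s+2f)$
      & \ref{S:Feedback} \\
    elements of a free wheeled operad & $\delta(2)$ & \ref{S:Feedback}
  \end{tabular}
\end{center}
Here $\delta$ is an explicit function. The depth counts how many times a
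path must change direction in order to get from a leg to an arbitrary
vertex; it is at most $2$ if every vertex leads to an output or is
reached from an input. None of the bounds depends on the signature or on
the number of vertices.

\subsection{Notation}

The set $\{1,\dotsc,n\}$ is written $[n]$, and $0\in\N$. All vector
spaces are over $\C$. The matrix with a single $1$, in position $(i,j)$,
is $E_{i,j}$. The group of characters of a finite abelian group $A$ is
$\widehat A$; the former is written multiplicatively and $A$ itself
additively.

\section{Networks and their values}
\label{Sec:Networks}

\subsection{Formal definition}

A \emph{signature} is a set $\Omega$ in which every element $x$ has an
arity $\alpha(x)\in\N$ and a coarity $\omega(x)\in\N$.

\begin{definition}
  A \textbf{closed network} of $\Omega$ has a finite set of vertices,
  each vertex $v$ carrying a decoration $D(v)\in\Omega$. A vertex
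  decorated by $x$ has $\alpha(x)$ \emph{input ports} and $\omega(x)$
  \emph{output ports}, numbered consecutively in that order. A bijection
  from the set of all output ports to the set of all input ports is
  given. Its pairs are the \emph{edges}, each directed from its
  \emph{tail} to its \emph{head}. Finally there is some number of
  \emph{free loops}, which meet no vertex.

  A general \textbf{network} may also have numbered \emph{input legs}
  and \emph{output legs}, which count as additional tails and heads
  respectively. Isomorphisms preserve decorations, port numbers, and leg
  numbers. A network is \textbf{acyclic} if it has no directed cycle and
  no free loop. A \textbf{sink} is a vertex without output ports.
\end{definition}

The acyclic networks are the networks of~\cite{H1}, and their isomorphism
classes form the free \PROP\ on $\Omega$. The others are obtained from
these by feedback, and give the free wheeled \PROP\ of~\cite{MMS}.

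Let $V=\C^d$, and let $T$ assign to every $x\in\Omega$ a linear map
$T_x\colon V^{\otimes\alpha(x)}\to V^{\otimes\omega(x)}$. The value
$\eval_T(G)$ of a network $G$ is obtained by placing $T_{D(v)}$ at every
vertex $v$ and contracting indices along the edges. For a closed network
with edge set $E$ and $l$ free loops, it is the number
\begin{equation} \label{Eq:Z}
  Z_d(G) = d^{\,l} \sum_{\kappa\colon E\to[d]} \ \prod_v
  T_{D(v)}\bigl[\text{the values of $\kappa$ at the ports of $v$}\bigr].
\end{equation}
This will be regarded as a polynomial in the entries of the $T_x$. Its
degree in the entries of $T_x$ is the number of vertices decorated by
$x$. If $l=0$ and $d'\leq d$, then $Z_d(G)$ specialises to $Z_{d'}(G)$
upon setting the surplus entries to zero.

\begin{definition}
  A network $G$ is \textbf{determined in dimension $d$} if every network
  $H$ with the same legs, acyclic or not, that satisfies
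  $\eval_T(H)=\eval_T(G)$ for all $T$ on $\C^d$ is isomorphic to $G$.
\end{definition}

Legs are easily disposed of. A \textbf{closure} of $G$ is formed by adding
some vertices, decorated by new and distinct symbols, and attaching the
legs to their ports. If $G$ and $H$ have the same values, then so have
their closures, formed in the same way. If these closures are isomorphic,
then so are $G$ and $H$. Hence $G$ is determined as soon as one of its
closures is.

\subsection{Connected components}

\begin{lemma} \label{L:Components}
  Let $d\geq3$, and let $G$ and $H$ be closed networks with
  $Z_d(G)=Z_d(H)$. Then they have the same number of free loops, and
  their remaining connected components can be paired off so that paired
  components have the same polynomial $Z_d$.
\end{lemma}
\begin{proof}
  The polynomial $Z_d(G)$ is $d^{\,l}$ times the product of the
  polynomials of the components. A component without edges is a single
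  vertex, and its polynomial is one of the variables.

  Consider any other component, say with $n$ vertices. In every $T_x$,
  replace the entry whose indices all equal $i$ by $t_i$, and replace all
  other entries by $0$. By connectedness only constant maps $\kappa$
  contribute to \eqref{Eq:Z}, so the result is $t_1^n+\dotsb+t_d^n$. This
  is irreducible, since $d\geq3$. Any factor of the original polynomial
  is homogeneous and keeps its degree under the substitution, so the
  original polynomial is irreducible too.

  Unique factorisation now pairs off the components so that their
  polynomials agree up to constant factors. The same substitution shows
  that these constants are $1$. What remains on either side is
  $d^{\,l}$.
\end{proof}

Thus a closed network is determined in dimension $d\geq3$ whenever all its
components are. A single vertex without ports is trivially determined.

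\section{Translation invariants}
\label{Sec:Invariants}

A cyclic word has no distinguished starting point, so anything computed
from it is a sum over all its shifts. The following lemma says that sums
of bounded degree lose nothing, provided that the data are rational.

\begin{lemma} \label{L:Orbit}
  Let $A$ be a finite abelian group generated by $c\geq1$ elements and
  acting on a finite set $Y$. Let $f,g\colon Y\to\Q$ satisfy
  \begin{equation} \label{Eq:Moments}
    \sum_{a\in A} \prod_{i=1}^r f(a+y_i) =
    \sum_{a\in A} \prod_{i=1}^r g(a+y_i)
  \end{equation}
  for all $r\leq3c+3$ and $y_1,\dotsc,y_r\in Y$. Then there is some
  $b\in A$ such that $g(y)=f(b+y)$ for all $y\in Y$.
\end{lemma}
\begin{proof}
  For $\chi\in\widehat A$, let
  $f_\chi(y)=\sum_{a\in A}\overline{\chi(a)}f(a+y)$, and define $g_\chi$
  likewise. Then $f=|A|^{-1}\sum_\chi f_\chi$, and translating $f$ by $b$
  multiplies $f_\chi$ by $\chi(b)$. If $\chi_1\dotsm\chi_r=1$, the
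  product $\prod_i f_{\chi_i}(y_i)$ is translation invariant. It is
  therefore equal to its average over $A$, which is a linear combination
  of the sums in \eqref{Eq:Moments}. Hence
  \begin{equation} \label{Eq:Fourier}
    \prod_{i=1}^r f_{\chi_i}(y_i) = \prod_{i=1}^r g_{\chi_i}(y_i)
    \qquad\text{if $r\leq3c+3$ and $\chi_1\dotsm\chi_r=1$.}
  \end{equation}
  Let $S=\{\chi : f_\chi\neq0\}$. Since $f$ is real, $f_{\chi^{-1}}$ is
  the complex conjugate of $f_\chi$, and likewise for $g$. The case
  $r=2$ of \eqref{Eq:Fourier} thus shows that $g_\chi=0$ for
  $\chi\notin S$, and that $g_\chi=\varphi(\chi)f_\chi$ for $\chi\in S$,
  where $|\varphi(\chi)|=1$ and $\varphi(\chi^{-1})=\varphi(\chi)^{-1}$.
  The general case then says that
  \begin{equation} \label{Eq:Short}
    \prod_{i=1}^r \varphi(\chi_i)=1
    \qquad\text{if $r\leq3c+3$, all $\chi_i\in S$, and
    $\chi_1\dotsm\chi_r=1$.}
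  \end{equation}
  It suffices to remove the bound on $r$. Indeed, $\varphi$ then extends
  to a character of the subgroup generated by $S$, and further to a
  character of $\widehat A$. Such a character has the form
  $\chi\mapsto\chi(b)$, and this $b$ is as required.

  First consider a single $\chi\in S$, of order $m$. If $u$ is a unit
  modulo $m$, then $f_{\chi^u}$ is a Galois conjugate of $f_\chi$,
  because $f$ is rational. Hence $\chi^u\in S$. By the Chinese remainder
  theorem, a residue $j$ modulo $m$ is a sum of two units unless $m$ is
  even and $j$ is odd, and in that case it is a sum of three. Write
  $j=u_1+\dotsb+u_t$ with units $u_i$ and $1\leq t\leq3$, and let
  $\psi(j)=\prod_i\varphi(\chi^{u_i})$. This does not depend on the
  decomposition, by \eqref{Eq:Short} for $r\leq6$.

  Clearly $\psi(0)=\varphi(\chi)\varphi(\chi^{-1})=1$. For every $j$, at
  least one of $j$ and $j+1$ is a sum of two units. Appending $1$ or $-1$
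  to that sum shows $\psi(j+1)=\psi(j)\varphi(\chi)$. Consequently
  $\psi(j)=\varphi(\chi)^j$ for all integers $j$. In other words, every
  power $\chi^j$ is a product of at most three elements of $S$ whose
  values under $\varphi$ multiply to $\varphi(\chi)^j$.

  Now let $R$ be the kernel of the natural map $\Z^S\to\widehat A$, and
  let $R'\subseteq R$ be generated by those elements that have at most
  $c+1$ non-zero coordinates. By \eqref{Eq:Short} and the previous
  paragraph, the homomorphism $\Z^S\to\C^\times$ defined by $\varphi$ is
  trivial on $R'$. It remains to see that $R'=R$.

  Let $B\subseteq\widehat A$ be generated by $S$; as a subgroup of
  $\widehat A$, it can be generated by $c$ elements. Given a prime $p$,
  choose $S_0\subseteq S$ with $|S_0|\leq c$ that spans $B/B^p$. The
  subgroup generated by $S_0$ has index $e$ prime to $p$ in $B$. For each
  $\chi\in S$, writing $\chi^e$ in terms of $S_0$ gives an element of
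  $R'$. Modulo these, $e$ times any element of $R$ is supported in $S_0$,
  and so lies in $R'$. Thus $R/R'$ is annihilated by an integer prime to
  $p$. This holds for all $p$, so $R=R'$.
\end{proof}

\section{Wheels}
\label{Sec:Wheels}

\subsection{Words}

For a word $w$ and a family $X=(X_a)$ of square matrices indexed by its
alphabet, let $w(X)$ be the corresponding product. The trace of $w(X)$ is
the value of the network obtained by closing $w$ into a wheel.

\begin{theorem} \label{S:Words}
  Let $w$ and $w'$ be words over any alphabet. If $\tr w(X)=\tr w'(X)$
  for all families $X$ of $6\times6$ matrices, then $w'$ is a cyclic
  shift of $w$.
\end{theorem}
\begin{proof}
  The alphabet $\Sigma$ may be taken to be finite. By homogeneity the
  words have the same length $N$, and one may assume $N\geq1$. Index
  their letters by $\Z/N$. For $1\leq r\leq6$, consider the $r\times r$
  matrices
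  \[
    X_a = \sum_{i\in\Z/r} \bigl( x_i E_{i,i} + y_{i,a}E_{i-1,i} \bigr)
    \qquad\text{for $a\in\Sigma$,}
  \]
  padded with zeroes to size $6\times6$. The expansion of $\tr w(X)$ is a
  sum over closed walks in $\Z/r$. At a position of $w$ holding the
  letter $a$, the walk either rests in a state $i$, with weight $x_i$, or
  steps from $i-1$ to $i$, with weight $y_{i,a}$.

  Let $g_1,\dotsc,g_r$ be positive integers with sum $N$. A walk of
  weight $\prod_{i=1}^r y_{i,a_i}x_i^{g_i-1}$ enters every state once,
  and is specified by the position $t$ at which it enters state $1$. The
  coefficient of this monomial is therefore the number of $t\in\Z/N$ for
  which the letters of $w$ at the positions
  \[
    t,\quad t+g_1,\quad\dotsc,\quad t+g_1+\dotsb+g_{r-1}
  \]
  are $a_1,\dotsc,a_r$. These numbers are thus the same for $w$ and $w'$.

  Let $A=\Z/N$ act on $Y=\Z/N\times\Sigma$ through the first factor. Let
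  $f(t,a)$ be $1$ if $w$ has the letter $a$ at position $t$, and $0$
  otherwise. Define $g$ similarly from $w'$. The above establishes
  \eqref{Eq:Moments} for $r\leq6$ when the $y_i$ lie at distinct
  positions. If two of them lie at the same position, then either one is
  redundant or both sides vanish. Lemma~\ref{L:Orbit} with $c=1$
  completes the proof.
\end{proof}

\subsection{Inverses}

In a free group, the matrix chosen for a letter fixes the matrix for its
inverse, so the preceding construction is not directly available. The two
can however be made independent to leading order.

\begin{theorem} \label{S:FreeGroup}
  Let $F$ be a free group, let $w,w'\in F$, and let $n\geq12$. If
  $\tr\rho(w)=\tr\rho(w')$ for all homomorphisms
  $\rho\colon F\to\SL_n(\C)$, then $w$ and $w'$ are conjugate.
\end{theorem}
\begin{proof}
  One may assume that $F$ has finite rank, and that $w$ and $w'$ are
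  cyclically reduced. Send one generator to
  $\mathrm{diag}(s,s,s^{-2},1,\dotsc,1)$ and the others to the identity.
  If that generator has exponent sum $e$ in $w$, then the trace is
  $2s^e+s^{-2e}+n-3$, which determines $e$. Hence $w$ and $w'$ have the
  same exponent sums. Every representation in $\GL_n(\C)$ arises from one
  in $\SL_n(\C)$ by rescaling the generators, so the traces agree for
  those as well. Padding with an identity block shows that they agree for
  $\GL_{12}(\C)$.

  Let $\Sigma$ consist of the generators and their inverses. Choose
  distinct lines $L_a\subset\C^2$ for $a\in\Sigma$, and let $P_a$ be the
  projection onto $L_a$ along $L_{a^{-1}}$. Then $P_a+P_{a^{-1}}=I$, and
  $P_aP_b=0$ precisely when $b=a^{-1}$. Choose matrices
  $X_a\in\GL_6(\C)$ for all $a\in\Sigma$, with no relation between $X_a$
  and $X_{a^{-1}}$. For $t\neq0$, define
  \[
    \rho_t(a) = t\,P_a\otimes X_a +
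    t^{-1}\,P_{a^{-1}}\otimes (X_{a^{-1}})^{-1}.
  \]
  Then $\rho_t(a)\rho_t(a^{-1})=(P_a+P_{a^{-1}})\otimes I=I$, so $\rho_t$
  extends to a representation of $F$ in $\GL_{12}(\C)$.

  If $w=a_1\dotsm a_N$, then $\tr\rho_t(w)$ is a Laurent polynomial in
  $t$ of degree at most $N$. Its coefficient of $t^N$ is
  \[
    \kappa(w)\,\tr w(X), \qquad\text{where }
    \kappa(w)=\tr(P_{a_1}\dotsm P_{a_N})
  \]
  and $w$ is read as a word over $\Sigma$. Write $P_a=\xi_a\eta_a$ as a
  column times a row. For $N\geq1$, the number $\kappa(w)$ is the product
  of the scalars $\eta_{a_i}\xi_{a_{i+1}}$, with indices taken
  cyclically. None of these vanishes, because $w$ is cyclically reduced.
  For $N=0$ one has $\kappa(w)=2$.

  Taking all $X_a=I$ now shows that $w$ and $w'$ have the same length,
  and that $\kappa(w)=\kappa(w')\neq0$. Therefore $\tr w(X)=\tr w'(X)$
  for all invertible $X_a$, and by continuity for all $X_a$. By
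  Theorem~\ref{S:Words}, $w'$ is a cyclic shift of $w$.
\end{proof}

\begin{remark}
  If $F$ has finite rank $q$, then each pair of distinct conjugacy
  classes has equal traces only on a proper subvariety of the irreducible
  variety $\SL_{12}(\C)^q$. Countably many such subvarieties cannot cover
  it. Hence there is a single representation of degree $12$ whose
  character separates all conjugacy classes of $F$.
\end{remark}

The next corollary is the consequence anticipated in~\cite{LLM}. The
deduction is short enough to be included.

\begin{corollary}
  For every free group $F$ of finite rank there is a constant $C$ with
  the following property. Any two non-conjugate elements of length at
  most $\ell$ have non-conjugate images in some finite quotient of $F$ of
  order at most $C\ell^{144}$.
\end{corollary}
\begin{proof}
  Send the generators to $12\times12$ matrices $X_1,\dotsc,X_q$ of
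  indeterminates, and let
  \[
    \Phi = \bigl(\tr w(X)-\tr w'(X)\bigr)
    \prod_{i=1}^q(\det X_i)^{\ell+1}.
  \]
  This is a polynomial over $\Z$ that is divisible by every $\det X_i$,
  and it is non-zero by Theorem~\ref{S:FreeGroup}. Its degree is at most
  $C_1\ell$ and its coefficients have absolute value at most $C_2^\ell$,
  where $C_1$ and $C_2$ depend only on $q$. By Chebyshev's estimates
  there is a constant $C_3$ such that the product of the primes $p$ with
  $C_1\ell<p\leq C_3\ell$ exceeds $C_2^\ell$. For one such $p$, the
  polynomial $\Phi$ is non-zero modulo $p$. Having degree less than $p$,
  it is non-zero at some point over $\mathbb{F}_p$. That point is a
  homomorphism $F\to\GL_{12}(\mathbb{F}_p)$ under which $w$ and $w'$ have
  different traces. Its image has order less than $p^{144}$.
\end{proof}

\section{Tours}
\label{Sec:Tours}

A general network is not a cycle, but it can be traversed by one. The
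plan is to thread a few closed walks through all the ports, to record
positions along these as in the proof of Theorem~\ref{S:Words}, and to
read off the edges as pairs of positions. The catch is that the walks
must be specified locally, since a tensor sees only the edges at its own
vertex.

\subsection{Formal definition and basic properties}

\begin{definition}
  A \textbf{guide} with $q$ colours consists of a set of $q$ colours,
  some of which are called \emph{spine colours}, together with a set of
  admissible colourings of the ports of each $x\in\Omega$. A colouring of
  the edges of a closed network is \emph{admissible} if it is admissible
  at every vertex. The network is \textbf{guided} if it has no free loops
  and exactly one admissible colouring. The edges that get spine colours
  then make up its \textbf{spine}.

  Let $P$ be the set of ports of a guided network. For $p\in P$, let
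  $\sigma p$ be the cyclically next port at the same vertex, and let
  $\beta p$ be the other end of the edge at $p$. Let $\theta p=\beta p$
  if that edge is in the spine, and $\theta p=p$ otherwise. The
  \textbf{tours} are the cycles of the permutation $\tau=\sigma\theta$.
  The \textbf{label} $\lambda(p)$ consists of the decoration of the
  vertex of $p$, the number of $p$ at that vertex, and the colour of the
  edge at $p$.
\end{definition}

The number of admissible colourings is a value of $Z_q$. Hence if $G$ is
guided, $H$ has no free loops, and $Z_d(G)=Z_d(H)$ for some $d\geq q$,
then $H$ is guided too.

\begin{lemma} \label{L:Tours}
  Consider the graph formed by all vertices and the spine edges of a
  guided network. If it has $a$ components and cyclomatic number $b$,
  then there are at most $a+b$ tours.
\end{lemma}
\begin{proof}
  With an empty spine there would be one tour for each vertex that has
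  ports. Adding an edge to the spine multiplies $\tau$ by a
  transposition, which either merges two tours or splits one. Add first
  the edges of a spanning forest. Each of them joins two components and
  so merges two tours, which leaves at most $a$ tours. Each of the
  remaining $b$ edges adds at most one.
\end{proof}

\subsection{Counting patterns}

\begin{definition}
  A \textbf{pattern} of size $k$ consists of a permutation $\pi$ of
  $[k]$, positive integers $g_1,\dotsc,g_k$, a set of allowed labels for
  each $i\in[k]$, and some disjoint two-element subsets of $[k]$ called
  \emph{links}. An \textbf{occurrence} of it in a guided network is a
  tuple $(p_1,\dotsc,p_k)$ of distinct ports such that:
  \begin{enumerate}
    \item the first of these ports to come after $p_i$ on its tour is
      $p_{\pi(i)}$, and it comes after $g_i$ steps;
    \item the label of $p_i$ is allowed for $i$;
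    \item $p_j=\beta p_i$ for every link $\{i,j\}$.
  \end{enumerate}
\end{definition}

In an occurrence, different cycles of $\pi$ lie on different tours. The
tour belonging to a cycle $\gamma$ has length
$g(\gamma)=\sum_{i\in\gamma}g_i$.

\begin{lemma} \label{L:Count}
  Let $G$ and $H$ be guided by the same guide with $q$ colours, and
  suppose $Z_d(G)=Z_d(H)$ for some $d\geq q(k+1)^3$. Then every pattern
  of size $k$ has equally many occurrences in $G$ and in $H$.
\end{lemma}
\begin{proof}
  Fix $\pi$, the allowed labels, and the links, but let
  $g=(g_1,\dotsc,g_k)$ vary. Let $N(g)$ be the number of occurrences. A
  \emph{configuration} consists of the admissible colouring and two maps
  $e,m\colon P\to\{0,\dotsc,k\}$ satisfying, for all ports $p$:
  \begin{itemize}
    \item if $m(p)=0$, then $e(p)=e(\tau^{-1}p)$;
    \item if $m(p)=i\neq0$, then $e(p)=i$,
      $e(\tau^{-1}p)=\pi^{-1}(i)$, and $\lambda(p)$ is allowed for $i$;
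    \item if $\{i,j\}$ is a link, then $m(p)=i$ if and only if
      $m(\beta p)=j$.
  \end{itemize}
  Thus $m$ places marks, and $e$ remembers the latest mark passed. Give
  the configuration the weight $\prod_p x_{e(p)}y_{m(p)}$, where
  $x_0=y_0=1$ and the other $x_i$ and $y_i$ are variables. Let $W$ be the
  sum of all weights.

  I claim that $W$ is a value of $Z_d$, for tensors that do not depend on
  the network. Let the state of an edge consist of its colour, the values
  of $e$ at its two ends, and one more number in $\{0,\dotsc,k\}$. This
  last number is the mark at the tail if that mark belongs to a link, and
  $0$ otherwise. There are $q(k+1)^3$ states. For a port $p$, the port
  $\tau^{-1}p=\theta\sigma^{-1}p$ is one of the ends of the edge at
  $\sigma^{-1}p$, and the colour of that edge tells which. Hence $e(p)$
  and $e(\tau^{-1}p)$ can both be read from the states of the edges at
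  the vertex of $p$. The third condition is checked at the head of each
  edge, by comparing the mark there with the last component of the state.
  Now define a tensor entry to be the sum of
  $\prod_p x_{e(p)}y_{m(p)}$, the product being over the ports of the
  vertex, taken over all markings of these ports that pass the local
  checks. Then \eqref{Eq:Z} is $W$. In particular, $W$ is the same for
  $G$ and $H$.

  On a tour without marks, $e$ is constant and otherwise arbitrary. If
  its length is $L$, such a tour therefore contributes the factor
  \[
    b_L = 1+x_1^L+\dotsb+x_k^L.
  \]
  So the part $W_0$ of $W$ that is free of the $y_i$ is the product of
  the $b_L$ over all tours. Let $W_1$ be the coefficient of
  $y_1\dotsm y_k$. It comes from configurations that use every mark
  exactly once. Their marked ports form an occurrence, for some $g$, and
  the marked tours contribute $x_1^{g_1}\dotsm x_k^{g_k}$. Hence, as
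  formal power series,
  \[
    \frac{W_1}{W_0} = \sum_g N(g)\,
    \frac{x_1^{g_1}\dotsm x_k^{g_k}}
      {\prod_{\gamma\text{ a cycle of }\pi} b_{g(\gamma)}}.
  \]
  The fraction multiplying $N(g)$ is $x_1^{g_1}\dotsm x_k^{g_k}$ plus
  terms of higher degree. The numbers $N(g)$ can thus be recovered from
  $W$, by induction on $g_1+\dotsb+g_k$.
\end{proof}

\subsection{Reconstruction}

\begin{theorem} \label{S:Guided}
  Let $G$ be a connected closed network that is guided with $q$ colours
  and has $c\geq1$ tours.
  \begin{enumerate}
    \item[\textup{(a)}]
      If $c=1$ and some decoration occurs exactly once in $G$, then $G$
      is determined in every dimension $d\geq64q$.
    \item[\textup{(b)}]
      In general, $G$ is determined in every dimension
      $d\geq q\bigl(c+1+12\,(c+1)!\bigr)^3$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  Suppose $Z_d(G)=Z_d(H)$. By Lemma~\ref{L:Components}, $H$ is connected
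  and has no free loops; hence it is guided. Comparing degrees shows that
  every decoration occurs equally often in $G$ and $H$, so they have
  equally many ports. Lemma~\ref{L:Count} applies to patterns of size at
  most $3$ in case~(a), and at most $c+12\,(c+1)!$ in case~(b).

  Let $L_1,\dotsc,L_c$ be the lengths of the tours of $G$. A \emph{frame}
  is a tuple of ports $(o_1,\dotsc,o_c)$ lying on distinct tours of these
  respective lengths. Frames are the occurrences of a pattern of size
  $c$, so $H$ has one. Counting ports shows that $H$ has no further
  tours.

  Let $X$ be the disjoint union of the sets $\Z/L_i$. A frame identifies
  $X$ with the set of ports, by sending $j\in\Z/L_i$ to $\tau^jo_i$. Let
  $\Lambda$ be the set of labels occurring in $G$ or $H$, and let $Y$ be
  the disjoint union of $X\times X$ and $X\times\Lambda$. Associate with
  the frame the function $f\colon Y\to\{0,1\}$ that has $f(p,p')=1$ when
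  $p'=\beta p$, and $f(p,\ell)=1$ when $\lambda(p)=\ell$, and is $0$
  elsewhere.

  It is enough to find frames of $G$ and $H$ that have the same function.
  For these give a bijection of ports that preserves $\tau$, $\beta$, and
  $\lambda$. It then preserves the spine, hence $\theta$, and hence also
  $\sigma=\tau\theta$, whose cycles are the vertices. So it is an
  isomorphism.

  Let $y_1,\dotsc,y_r\in Y$. Together with the $c$ origins, these mention
  at most $c+2r$ points of $X$. The condition $f(y_1)\dotsm f(y_r)=1$
  prescribes some labels and links for these points, whose relative
  positions on the tours are fixed by $X$. Unless the condition is
  contradictory for all networks, the frames satisfying it are therefore
  in bijection with the occurrences of a pattern of size at most $c+2r$.

  In case~(a), require in addition that $o_1$ is port number $1$ of the
  vertex with the unique decoration. This is a condition on its label,
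  and it leaves exactly one frame in each network. Taking $r=1$ above
  shows that these two frames have the same function.

  In case~(b), one may take any $r\leq6\,(c+1)!$. It follows that
  \begin{equation} \label{Eq:Frames}
    \sum_{\text{frames of $G$}}\Phi(f) =
    \sum_{\text{frames of $H$}}\Phi(f)
  \end{equation}
  for every polynomial $\Phi$ on $\Q^Y$ of degree at most $6\,(c+1)!$.
  The group $A=\prod_i\Z/L_i$ acts on $X$, and so on $Y$, and moving the
  origins along their tours translates $f$. The functions of the frames
  of $H$ thus form at most $c!$ orbits under $A$.

  Suppose that the function $f_0$ of some frame of $G$ lies in none of
  these orbits. By Lemma~\ref{L:Orbit}, there is for each of them a
  rational $A$-invariant polynomial of degree at most $3c+3$ that
  vanishes on the orbit but not at $f_0$. Let $\Phi$ be the product of
  the squares of these polynomials. Its degree is at most
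  $2(3c+3)\,c!=6\,(c+1)!$. It makes the left hand side of
  \eqref{Eq:Frames} positive and the right hand side zero, which is a
  contradiction.
\end{proof}

\section{Completeness}
\label{Sec:Completeness}

It remains to supply guides. The simplest is the \textbf{first output
guide}. It has two colours, and requires an edge to have the spine colour
precisely when its tail is the first output port of a vertex. Every closed
network without free loops is guided by it.

\subsection{Acyclic networks}

Let $G$ be an acyclic network. Close it by attaching all legs to a single
new vertex $\partial$. Let $W_0=\{\partial\}$. For odd $j$, let $W_j$
consist of $W_{j-1}$ and all vertices from which there is a directed path
to $W_{j-1}$. For even $j>0$, let $W_j$ consist of $W_{j-1}$ and all
vertices to which there is a directed path from $W_{j-1}$.

\begin{definition}
  The \textbf{depth} of $G$ is the least $z$ such that $W_z$ contains all
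  vertices.
\end{definition}

The depth is finite if and only if every component of $G$ has a leg.

\begin{example}
  If every vertex of $G$ leads to an output leg or can be reached from an
  input leg, then the depth is at most $2$. This allows any number of
  units and counits in an expression for Hopf algebras. Large depth
  requires a long path that keeps changing direction, as in a chain of
  cups and caps.
\end{example}

\begin{theorem} \label{S:Acyclic}
  An acyclic network without sinks is determined in every dimension
  $d\geq128$. An acyclic network of depth $z$ is determined in every
  dimension $d\geq128(z+1)^2$.
\end{theorem}
\begin{proof}
  If $\partial$ has no ports, then in both cases the network is empty,
  and there is nothing to prove. Otherwise it suffices to find a guide,
  with $2$ and $2(z+1)^2$ colours respectively, for which the spine of
  the closure is a spanning tree. There is then one tour by
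  Lemma~\ref{L:Tours}, and Theorem~\ref{S:Guided}(a) applies because the
  decoration of $\partial$ is unique.

  For a network without sinks, use the first output guide, modified so
  that no edge leaving $\partial$ is in the spine. Every other vertex is
  the tail of exactly one spine edge. Following these edges must lead to
  $\partial$, by acyclicity, so they form a spanning tree.

  For a network of depth $z$, let the \emph{level} $\ell(v)$ of a vertex
  be the least $j$ with $v\in W_j$. Call an edge at $v\neq\partial$ a
  \emph{witness} for $v$ if its other end has level at most $\ell(v)$,
  and it leaves $v$ when $\ell(v)$ is odd, but enters $v$ when $\ell(v)$
  is even. The function $\ell$ has the following properties:
  \begin{enumerate}
    \item[(i)] $\ell(v)=0$ if and only if $v=\partial$;
    \item[(ii)] for every edge from $u$ to $v$, the level $\ell(u)$ is at
      most the least odd number $\geq\ell(v)$, and $\ell(v)$ is at most
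      the least positive even number $\geq\ell(u)$;
    \item[(iii)] every vertex other than $\partial$ has a witness.
  \end{enumerate}
  No other function $\ell'$ into $\N$ has them. Indeed, (i) and~(ii)
  imply by induction on $j$ that $\ell'\leq j$ on $W_j$. Conversely,
  suppose $\ell'(v)=j>0$, and follow witnesses from $v$. As long as the
  value of $\ell'$ stays $j$, the steps all go with the edges or all go
  against them. By acyclicity a smaller value is eventually reached, and
  induction on $j$ gives $v\in W_j$.

  Let the colour of an edge consist of two numbers in $\{0,\dotsc,z\}$,
  one for each end, and a flag that says whether it is a spine edge.
  Require at each vertex that the numbers at its own ports agree, and
  that (i)--(iii) hold there. By the above, this forces the numbers to be
  the levels. An edge cannot be a witness for both its ends, since their
  levels would then be equal and of different parity. Require finally
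  that the flag is set precisely on those edges that are the first
  witness of some vertex, in the order of the ports. This too can be
  checked locally. The closure is now guided. Following first witnesses
  leads from every vertex to $\partial$, so the spine is a spanning tree.
\end{proof}

\begin{corollary} \label{Kor:Embedding}
  Let $\Omega$ be a countable signature in which every element has
  positive coarity, and let $V=\C^{128}$. Then there is an injective
  \PROP\ homomorphism from the free \PROP\ on $\Omega$ into $\Hom_V$.
\end{corollary}
\begin{proof}
  Choose the entries of all the $T_x$ to be algebraically independent
  over $\Q$. The entries of $\eval_T(G)$ are polynomials in these with
  integer coefficients. Two networks that have the same value for this
  $T$ therefore have the same value for all $T$, and are isomorphic by
  Theorem~\ref{S:Acyclic}.
\end{proof}

\subsection{Networks with feedback}

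Let $\delta(c)=2\bigl(c+1+12\,(c+1)!\bigr)^3$.

\begin{theorem} \label{S:Feedback}
  Let $G$ be a network with at most $s$ sinks, obtained from an acyclic
  network by at most $f$ feedbacks. Then $G$ is determined in every
  dimension $d\geq\delta(1+s+2f)$.

  If all vertices of a network have coarity $1$, then it is determined in
  every dimension $d\geq\delta(2)$, regardless of the number of
  feedbacks.
\end{theorem}
\begin{proof}
  Close the network by attaching all output legs to one new sink, and
  each input leg to a new vertex of its own. By
  Lemma~\ref{L:Components}, it suffices to treat each connected component
  of the closure that has at least one edge. Use the first output guide.

  Every vertex that is not a sink is the tail of exactly one spine edge.
  Hence a component of the spine is either a tree containing exactly one
  sink, or has cyclomatic number $1$ and contains a directed cycle. There
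  are at most $1+s$ components of the first kind. There are at most $f$
  of the second, because these cycles are disjoint and each of them uses
  a feedback. By Lemma~\ref{L:Tours} there are at most $1+s+2f$ tours,
  and the first claim follows from Theorem~\ref{S:Guided}(b).

  If all vertices have coarity $1$, then every edge of the closure is in
  the spine. Each component of the closure is then a single component of
  the spine, and so has at most two tours.
\end{proof}

The networks in the second claim include all elements of free wheeled
operads. As in Corollary~\ref{Kor:Embedding}, a free wheeled operad on
countably many generators is therefore represented faithfully on one
space of dimension $\delta(2)$.

These theorems do not answer Selinger's question in full. They give no
absolute bound for networks that have both many sinks and large depth,
nor for networks with many feedbacks and vertices of higher coarity. A
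test case is a single generator with two inputs and two outputs. A closed
network then encodes an arbitrary pair of permutations, and I know of no
guide with a bounded number of colours that gives all connected such
networks a bounded number of tours.

Nor are the constants claimed to be sharp. By \eqref{Eq:Pare}, the least
dimension that works lies between $3$ and $6$ in Theorem~\ref{S:Words},
and between $3$ and $12$ in Theorem~\ref{S:FreeGroup}. Whether $3$ is
enough in either case is not decided here.

\begin{thebibliography}{99}

\bibitem{Bernardi}
  O.~Bernardi,
  A characterization of the Tutte polynomial via combinatorial
  embeddings,
  \emph{Ann.\ Comb.} \textbf{12} (2008), 139--153.

\bibitem{BGKSZ}
  F.~Bonchi, F.~Gadducci, A.~Kissinger, P.~Soboci\'nski, and F.~Zanasi,
  String diagram rewrite theory III: Confluence with and without
  Frobenius, arXiv:2109.06049.

\bibitem{Domokos}
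  M.~Domokos,
  Typical separating invariants,
  \emph{Transform.\ Groups} \textbf{12} (2007), 49--63.

\bibitem{GM}
  F.~A.~Gr\"unbaum and C.~C.~Moore,
  The use of higher-order invariants in the determination of generalized
  Patterson cyclotomic sets,
  \emph{Acta Cryst.} \textbf{A51} (1995), 310--323.

\bibitem{HHP}
  M.~Hasegawa, M.~Hofmann, and G.~Plotkin,
  Finite dimensional vector spaces are complete for traced symmetric
  monoidal categories,
  in \emph{Pillars of Computer Science}, Lecture Notes in Comput.\ Sci.\
  4800, Springer, 2008, 367--385.

\bibitem{H1}
  L.~Hellstr\"om,
  Network Rewriting I: The Foundation,
  arXiv preprint, April 2012.

\bibitem{H2}
  L.~Hellstr\"om,
  Network Rewriting II: Bi- and Hopf Algebras,
  in \emph{26th International Conference on Rewriting Techniques and
  Applications}, LIPIcs, 2015, 194--208.

\bibitem{Horowitz}
  R.~D.~Horowitz,
  Characters of free groups represented in the two-dimensional special
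  linear group,
  \emph{Comm.\ Pure Appl.\ Math.} \textbf{25} (1972), 635--649.

\bibitem{LLM}
  S.~Lawton, L.~Louder, and D.~B.~McReynolds,
  Decision problems, complexity, traces, and representations,
  \emph{Groups Geom.\ Dyn.} \textbf{11} (2017), 165--188.

\bibitem{MMS}
  M.~Markl, S.~Merkulov, and S.~Shadrin,
  Wheeled PROPs, graph complexes and the master equation,
  \emph{J.~Pure Appl.\ Algebra} \textbf{213} (2009), 496--535.

\bibitem{Pebody}
  L.~Pebody,
  The reconstructibility of finite abelian groups,
  \emph{Combin.\ Probab.\ Comput.} \textbf{13} (2004), 867--892.

\bibitem{Selinger}
  P.~Selinger,
  Finite dimensional Hilbert spaces are complete for dagger compact
  closed categories,
  \emph{Log.\ Methods Comput.\ Sci.} \textbf{8} (2012), no.~3, paper~6.

\end{thebibliography}

\end{document}
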